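\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}

\makeatletter
\renewcommand{\@seccntformat}[1]{\@nameuse{the#1}.\quad}
\makeatother

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the Ramsey Numbers of Odd Cycles\\ with Many Colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=3pt
\maketitle

\begin{abstract}
 Let $R_k(C_n)$ be the least $N$ such that every colouring of the edges of
 $K_N$ with $k$ colours contains a monochromatic cycle on $n$ vertices.

 A conjecture of Bondy and Erd\H{o}s asserts that
 $R_k(C_n)=2^{k-1}(n-1)+1$ for odd $n>3$. Jenssen and Skokan proved it for
 fixed $k$ and large $n$, with no effective bound on $n$, while Day and
 Johnson disproved it for fixed $n$ and large $k$. We show that, for odd
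 $n\to\infty$ and uniformly in $k\ge2$,
 $$
  R_k(C_n)\le(1+o(1))\,2^{k-1}n\cdot k^{73k/n}.
 $$
 Thus the conjecture is asymptotically true as soon as $n\gg k\log k$, and
 it gives the right base of the exponential,
 $$
  R_k(C_n)=(2+o(1))^kn,\qquad\text{as $k\to\infty$,}
 $$
 as soon as $n\gg\log k$.
\end{abstract}

\section{Introduction}

 This note concerns monochromatic odd cycles of a prescribed length, when
 both the length and the number of colours may grow. We write $v(G)$ for
 the order of a graph $G$, and $G[W]$ for its subgraph induced by a set
 $W$. A vertex \emph{meets} a colour if it is an end of an edge of that
 colour. Logarithms are natural, and $n$ is always odd.

 The Ramsey number $R_k(C_n)$ is the least $N$ for which every
 $k$-colouring of the edges of $K_N$ contains a monochromatic $C_n$. A
 monochromatic $K_{n-1}$ has no $C_n$, and one can double the order of such
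 an example by joining two copies of it in a new colour. Hence
 \begin{equation}\label{eq:lower}
  R_k(C_n)\ge 2^{k-1}(n-1)+1 .
 \end{equation}
 The conjecture of Bondy and Erd\H{o}s \cite{BE} is that equality holds
 for all $n>3$.

 For fixed $k$ and large $n$ the problem has been solved. The case $k=2$ is
 classical \cite{BE,FS,Rosta}. For $k=3$, {\L}uczak \cite{Lucz} found the
 asymptotic value, and Kohayakawa, Simonovits, and Skokan \cite{KSS} the
 exact one. {\L}uczak, Simonovits, and Skokan \cite{LSS} proved that
 $R_k(C_n)\le k2^kn+o(n)$ for each $k\ge4$. Finally, Jenssen and Skokan
 \cite{JS} showed that \eqref{eq:lower} is an equality whenever
 $n\ge n_0(k)$. Their proof uses regularity and compactness, and gives no
 effective bound on $n_0(k)$.

 Some relation between $n$ and $k$ is necessary. Day and Johnson \cite{DJ}
 showed that the conjecture fails for every fixed $n$ and large $k$, and
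 Steiner \cite{Steiner} has recently proved that
 $R_k(C_n)^{1/k}\to\infty$ for every fixed $n$. The upper bounds valid for
 all $n$ and $k$ are far from \eqref{eq:lower}. The oldest is
 $R_k(C_n)\le(k+2)!\,n$, see \cite{BE,EG}. Axenovich, Cames van Batenburg,
 Janzer, Michel, and Rundstr\"om \cite{ACJMR} obtained
 $$
  R_k(C_n)\le(2n-4)^k\,k^{2k/(n-1)}+1,
 $$
 which was refined in \cite{MMPZ,HYC}; the refinements still contain a
 factor $(n-2)^k$. If $n$ is a fixed positive power of $k$, all these
 bounds are of the form $2^{\Theta(k\log k)}$, whereas \eqref{eq:lower} is
 $2^{k+o(k)}$. Our result closes this gap.

 \begin{theorem}\label{thm:main}
  For every $\eps>0$ there is an $n_0$ such that, for all odd $n\ge n_0$
  and all $k\ge2$,
  $$
   R_k(C_n)\le(1+\eps)\,2^{k-1}n\cdot k^{73k/n}.
  $$
 \end{theorem}

 The point is that $n_0$ does not depend on $k$. Together with
 \eqref{eq:lower}, the theorem immediately gives the following.

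 \begin{corollary}\label{cor:main}
  Let $n$ be odd and $k\ge2$.
  \begin{enumerate}\itemsep=0pt
   \item[(i)] If $n/(k\log k)\to\infty$, then
    $R_k(C_n)=(1+o(1))2^{k-1}n$.
   \item[(ii)] If $k\to\infty$ and $n/\log k\to\infty$, then
    $R_k(C_n)=(2+o(1))^kn$.
   \item[(iii)] There is an absolute constant $A$ such that
    $R_k(C_n)\le A^kn$ whenever $n\ge\log k$.
  \end{enumerate}
 \end{corollary}

 We do not obtain the exact formula in the range of (i); see
 Remark~\ref{rem:exact}. Nor do we improve the bounds of
 \cite{ACJMR,MMPZ,HYC} when $n$ is fixed.

 The proof has two parts. In Section~\ref{sec:few} we prove a sharp
 weighted bound for colourings in which each vertex meets a bounded number
 of colours. In Section~\ref{sec:many} we reduce an arbitrary colouring to
 that case, losing a factor only slightly larger than $2$ for each colour
 removed. The reduction uses the vertex weights and the ball-growing
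 argument of \cite{ACJMR}. There a ball costs a factor $2n-4$, the bound on
 its chromatic number. The main new step is to bring this cost down to
 nearly $2$ by discarding the edges of a breadth-first search tree.

\section{Tools}

 A pair $(A,B)$ of disjoint vertex sets is \emph{$\rho$-regular} if,
 whenever $A'\subseteq A$ and $B'\subseteq B$ satisfy $|A'|\ge\rho|A|$ and
 $|B'|\ge\rho|B|$, the edge densities of $(A',B')$ and $(A,B)$ differ by at
 most $\rho$. We need Szemer\'edi's Regularity Lemma \cite{Szem} and the
 standard embedding lemma of {\L}uczak's connected matching method
 \cite{Lucz}; see also \cite{FL,JS}.

 \begin{lemma}\label{lem:embed}
  For all $0<d,\eta<1$ there is a $\rho>0$ such that for every $t$ there
  is an $L_0$ with the following property. Let $V_1,\dots,V_t$ be disjoint
  sets of $L\ge L_0$ vertices each in a graph $G$. Let $Q$ be a connected
  non-bipartite graph on $\{1,\dots,t\}$ such that $(V_i,V_j)$ is
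  $\rho$-regular of density at least $d$ for each edge $ij$ of $Q$. If $Q$
  has a matching of $s$ edges, then $G$ contains $C_n$ for every odd $n$
  with $L_0\le n\le(1-\eta)2sL$.
 \end{lemma}

 A \emph{cover} of a graph is a function $\phi$ from its vertices to
 $\{0,\frac12,1\}$ such that $\phi(x)+\phi(y)\ge1$ for each edge $xy$. Its
 \emph{size} is $\sum_x\phi(x)$. The next lemma is a variant of the
 decomposition of Figaj and {\L}uczak \cite{FL} that was used in \cite{LSS}.

 \begin{lemma}\label{lem:decomp}
  For all $K,\delta>0$ there is an $n_0$ such that the following holds for
  odd $n\ge n_0$. From any $C_n$-free graph $G$ with $v(G)\le Kn$ one can
  delete at most $\delta n^2$ edges so that each non-bipartite component of
  the remaining graph has a cover of size at most $(1+\delta)n/2$.
 \end{lemma}

 \begin{proof}
  If $v(G)\le n$, take $\phi\equiv\frac12$. Otherwise, choose $d$ and
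  $\eta$ small in terms of $K$ and $\delta$, and then choose $\rho$
  sufficiently small. The Regularity Lemma gives clusters $V_1,\dots,V_t$
  of a common size $L$, where $t\ge1/\rho$ is bounded in terms of $\rho$,
  which cover all but $\rho v(G)$ vertices and form at most $\rho t^2$
  pairs that are not $\rho$-regular. Keep only the edges in $\rho$-regular
  pairs of density at least $d$. This deletes at most
  $(d+3\rho)K^2n^2\le\delta n^2$ edges. These pairs define the reduced
  graph on $\{1,\dots,t\}$. Each non-bipartite component of what remains of
  $G$ lies in the clusters of a non-bipartite component $Q$ of the reduced
  graph.

  Choose disjoint sets $V_{i'},V_{i''}\subseteq V_i$ of size
  $\lfloor L/2\rfloor$. Let $Q^*$ be obtained from $Q$ by replacing each
  vertex $i$ with $i',i''$ and each edge with a complete bipartite graph.
  Then $Q^*$ is connected and non-bipartite, and its edges correspond to
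  $3\rho$-regular pairs of density at least $d/2$. By
  Lemma~\ref{lem:embed}, every matching of $Q^*$ has at most
  $(1+\delta)n/L$ edges. By K\H{o}nig's theorem, some set $I$ of at most
  $(1+\delta)n/L$ vertices of $Q^*$ meets all edges of the form $i'j''$.
  For $i\in V(Q)$ and $x\in V_i$, put $\phi(x)=|I\cap\{i',i''\}|/2$. If
  $ij$ is an edge of $Q$, then $I$ meets both $i'j''$ and $j'i''$, so
  $\phi$ is a cover. Its size is $|I|L/2\le(1+\delta)n/2$.
 \end{proof}

 The remaining two tools deal with short odd cycles. The first says that
 lying on a short odd cycle is a property which spreads, at a small cost,
 along paths that avoid a breadth-first search tree. What matters is that
 the bound is linear in $r+s$.

 \begin{lemma}\label{lem:ears}
  Let $T$ be a breadth-first search tree of depth at most $r$ in a
  connected graph $G$. Let $P=p_0p_1\dots p_s$, $s\ge1$, be a path of $G$
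  with no edge in $T$, and suppose that $p_0$ and $p_1$ have the same
  depth. Then the edge $p_{s-1}p_s$ lies on an odd cycle of length at most
  $4r+3s$.
 \end{lemma}

 \begin{proof}
  The depths of adjacent vertices differ by at most one. Since $P$ has no
  edge in $T$, it follows that neither of two consecutive vertices of $P$
  is an ancestor of the other.

  Call $p_l$ \emph{free} if none of its proper ancestors lies on $P$. If
  $p_l$ is not free, let $p_m$ be its nearest proper ancestor on $P$, and
  call the path of $T$ from $p_l$ to $p_m$ a \emph{short ear}. Its length
  is the difference of the depths of its ends, so it has at most $|l-m|-1$
  inner vertices. If there are at least two free vertices, the \emph{long
  ear} is the path of $T$ joining the first and the last of them; it has at
  most $2r-1$ inner vertices. No inner vertex of an ear lies on $P$. An ear
  with ends $p_l$ and $p_m$ \emph{spans} the indices strictly between $l$
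  and $m$.

  We claim that each $i\in\{1,\dots,s-1\}$ is spanned by an ear. Start at
  $p_{i-1}$ and pass repeatedly to the nearest proper ancestor on $P$. We
  never visit $p_i$. Thus we either use a short ear spanning $i$, or stop
  at a free vertex with index less than $i$. Starting at $p_{i+1}$, we
  likewise find a short ear spanning $i$, or a free vertex with index
  greater than $i$. So if no short ear spans $i$, then the long ear does.

  Take a minimal family of short ears spanning all the indices that are
  spanned by short ears. Among three intervals with a common point, one
  lies in the union of the other two. Hence no index is spanned by three
  ears of the family, and these ears have at most $2(s-1)$ inner vertices
  in total. Let $Z$ be the odd cycle formed by $p_0p_1$ and the path of $T$
  between $p_0$ and $p_1$. Let $H$ be the union of $P$, $Z$, the chosen
  short ears, and the long ear if there is one. Then
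  $$
   v(H)\le(s+1)+(2r-1)+2(s-1)+(2r-1)\le4r+3s .
  $$
  An ear spanning $i$ forms, with a subpath of $P$, a cycle through
  $p_{i-1}p_i$ and $p_ip_{i+1}$. Therefore $P$ and $Z$ lie in a single
  block of $H$. It remains to recall that every edge of a $2$-connected
  non-bipartite graph lies on an odd cycle.
 \end{proof}

 In an edge-coloured graph, call an edge \emph{odd} if it lies on a
 monochromatic odd cycle with fewer than $n$ vertices. A large dense graph
 of odd edges would allow us to stretch one such cycle to length $n$.

 \begin{lemma}\label{lem:crude}
  Suppose that an edge-coloured graph has no monochromatic $C_n$. Let $F$
  be a subgraph with $m$ vertices and at least $m^2/4$ edges, all of them
  odd. If each vertex meets at most $s$ colours in $F$, then $m\le16s^2n$.
 \end{lemma}

 \begin{proof}
  Let $N_a(u)$ be the neighbourhood of $u$ in colour $a$ in $F$, and let
  $d_a(u)=|N_a(u)|$. Call two distinct vertices $v,v'$ \emph{$a$-close} if
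  $|N_a(v)\cap N_a(v')|\ge n$.

  We claim that the graph of $a$-close pairs on $N_a(u)$ has no subgraph of
  minimum degree at least $n$. Suppose it has one, and let $v_0$ be a
  vertex of this subgraph. The edge $uv_0$ lies on a cycle of colour $a$
  and length $n-2t$, for some $t\ge1$. Choose greedily distinct vertices
  $v_1,z_1,\dots,v_t,z_t$ outside this cycle, where $v_i$ is a neighbour of
  $v_{i-1}$ in the subgraph and $z_i\in N_a(v_{i-1})\cap N_a(v_i)$. At each
  step there are at least $n$ candidates and fewer than $n$ used vertices.
  Replacing the edge $v_0u$ with the path $v_0z_1v_1\dots z_tv_tu$ gives a
  monochromatic $C_n$, which proves the claim.

  Now count the tuples $(a,u,v,v')$ with $v,v'\in N_a(u)$. By convexity,
  their number is $\sum_u\sum_ad_a(u)^2\ge m^3/(4s)$. By the claim,
  $N_a(u)$ contains at most $nd_a(u)$ unordered $a$-close pairs. So there
  are at most $(2n+1)m^2$ tuples in which $v,v'$ are equal or $a$-close.
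  Each ordered pair $(v,v')$ occurs in at most $sn$ of the other tuples.
  Thus $m\le4s(2n+1+sn)\le16s^2n$.
 \end{proof}

\section{Few colours}\label{sec:few}

 The aim of this section is the following weighted bound.

 \begin{lemma}\label{lem:few}
  For all $\eps,J,K>0$ there are $\delta>0$ and $n_0$ such that the
  following holds for odd $n\ge n_0$. Let $G$ be an edge-coloured graph
  with $v(G)\le Kn$, with at most $\delta n^2$ non-adjacent pairs, and with
  no monochromatic $C_n$. If each vertex $x$ meets $j(x)\le J$ colours,
  then
  $$
   \sum_{x\in V(G)}2^{-j(x)}\le\Big(\frac12+\eps\Big)n .
  $$
 \end{lemma}

 A monochromatic $K_{n-1}$ shows that the constant $\frac12$ is best
 possible. We shall derive Lemma~\ref{lem:few} from an inequality for
 systems of covers.

 A \emph{system} is a finite set $X$ in which each element $x$ has a finite
 set $A(x)$ of \emph{labels}, and a value $\phi_a(x)\in\{0,\frac12,1\}$ for
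 each $a\in A(x)$. We put $\phi_a(x)=0$ for $a\notin A(x)$. Two elements
 $x,y$, not necessarily distinct, are \emph{linked} if
 $\phi_a(x)+\phi_a(y)\ge1$ for some $a\in A(x)\cap A(y)$.

 \begin{lemma}\label{lem:halving}
  Let $m,D\ge0$. Suppose that in a system
  \begin{enumerate}\itemsep=0pt
   \item[(a)] $\sum_{x\in X}\phi_a(x)\le m$ for each label $a$;
   \item[(b)] for each $x\in X$, at most $D$ elements are not linked to
    $x$.
  \end{enumerate}
  Then $\sum_{x\in X}2^{-|A(x)|}\le m+2D$.
 \end{lemma}

 \begin{proof}
  Consider the finitely many systems which satisfy (a) and (b) and arise
  from the given one by deleting elements and removing labels from the sets
  $A(x)$. We may assume that the given system has the largest value $M$ of
  the sum among them, and that it is non-empty.

  Choose $x$ for which $j=|A(x)|$ is smallest. Let $X_1$ be the set of
  elements not linked to $x$. Divide the other elements $y$ into $X_2$,
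  $X_3$, and $X_4$, according as the largest value of $\phi_a(y)$ over
  $a\in A(x)\cap A(y)$ is $1$, $\frac12$, or $0$. Let $M_i$ be the
  contribution of $X_i$ to $M$. Then $M_1\le D$ and, by the choice of $x$,
  $$
   M_2+\frac12M_3\le2^{-j}\sum_{a\in A(x)}\sum_{y\in X}\phi_a(y)
   \le j2^{-j}m\le\frac m2 .
  $$
  Delete $X_1\cup X_2$, and from each $y\in X_4$ remove one label of
  $A(x)\cap A(y)$. A removed label has value $0$ at $y$ and value at most
  $\frac12$ at every remaining element, so no link between remaining
  elements is lost. The new system therefore satisfies (a) and (b), and so
  $M_3+2M_4\le M$. Consequently,
  $$
   M=M_1+\Big(M_2+\frac12M_3\Big)+\frac12(M_3+2M_4)
   \le D+\frac m2+\frac M2,
  $$
  as required.
 \end{proof}

 \begin{proof}[Proof of Lemma~\ref{lem:few}]
  At most $JK$ colours meet more than $n$ vertices. Apply
  Lemma~\ref{lem:decomp} to each of them, and delete the edges it
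  specifies. Now every non-bipartite monochromatic component has a cover of
  size at most $(1+\delta)n/2$; for the other colours we take
  $\phi\equiv\frac12$. At most $\xi^2n^2$ pairs are non-adjacent, where
  $\xi=\sqrt{(JK+1)\delta}$. Hence all but at most $2\xi n$ vertices have
  at most $\xi n$ non-neighbours. Call these vertices \emph{good}.

  Consider the monochromatic components with at least one edge. Suppose
  that $x$ lies in $b(x)$ bipartite and $c(x)$ non-bipartite ones, so that
  $b(x)+c(x)\le j(x)$. As in Hansel's argument \cite{Hansel}, choose one
  side of each bipartite component independently and uniformly at random,
  and delete all the chosen sides. A vertex $x$ survives with probability
  $2^{-b(x)}$. So, for some outcome, the set $X$ of surviving good vertices
  satisfies
  $$
   \sum_{x\in X}2^{-c(x)}\ge\sum_{x\in V(G)}2^{-j(x)}-2\xi n .
  $$
  Make $X$ into a system, taking the non-bipartite components as labels and
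  their covers as values. No edge of a bipartite component lies inside $X$,
  so adjacent vertices of $X$ are linked. Lemma~\ref{lem:halving}, with
  $m=(1+\delta)n/2$ and $D=\xi n+1$, gives
  $$
   \sum_{x\in V(G)}2^{-j(x)}\le(1+\delta)\frac n2+4\xi n+2 .
  $$
  This is at most $(\frac12+\eps)n$ if $\delta$ is small and $n$ is large.
 \end{proof}

 \begin{remark}
  With $J=k$ and $K=2^k$, Lemma~\ref{lem:few} already gives
  $R_k(C_n)=2^{k-1}n+o(n)$ for fixed $k$. Thus, for this asymptotic
  statement, Lemma~\ref{lem:halving} replaces the nonlinear optimisation
  of~\cite{JS}.
 \end{remark}

\section{Many colours}\label{sec:many}

 Throughout this section $k\ge2$, and $n$ is larger than a suitable
 absolute constant. We fix an edge-colouring of $K_N$ with no monochromatic
 $C_n$, in which each vertex meets at most $k$ colours. Odd edges are
 always taken with respect to this colouring. Set
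 $$
  R=\Big\lfloor\frac n8\Big\rfloor,\qquad
  \gamma=\frac1{k^3n},\qquad
  \beta=\frac{2\gamma^{-1/R}}{1-1/R}>2 .
 $$

 A \emph{configuration} consists of a set $X$ of vertices, two disjoint
 sets of colours $O(x)$ and $S(x)$ for each $x\in X$, and a set of
 \emph{discarded} edges, each charged to one of its ends. We require that
 \begin{enumerate}\itemsep=0pt
  \item[(A)] each $x\in X$ has $|O(x)|+|S(x)|\le k$, and is charged with at
   most $k-|O(x)|$ edges;
  \item[(B)] if $xy$ is an undiscarded edge of colour $a$ inside $X$, then
   either $a\in O(x)\cap O(y)$, or $a\in S(x)\cap S(y)$ and $xy$ is odd.
 \end{enumerate}
 We call the edge $xy$ \emph{open} in the first case of (B), and
 \emph{settled} in the second. The \emph{weight} of $x\in X$ is
 $$
  w(x)=\beta^{-|O(x)|}\,2^{-|S(x)|},
 $$
 and the weight of a set is the sum of the weights of its vertices.

 \begin{lemma}\label{lem:reduce}
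  There is a configuration with $w(X)\ge N\beta^{-k}$ such that
  \begin{enumerate}
   \item[(C)] for each $x\in X$ and each colour $a$, the vertices joined to
    $x$ by open edges of colour $a$ have total weight less than
    $\gamma w(X)$.
  \end{enumerate}
 \end{lemma}

 \begin{proof}
  Begin with $X=V(K_N)$ and no discarded edges. Let $O(x)$ be the set of
  colours that $x$ meets, and let $S(x)=\emptyset$. This configuration has
  weight at least $N\beta^{-k}$. It suffices to show that whenever (C)
  fails we can decrease $\sum_{y\in X}|O(y)|$ without decreasing $w(X)$.

  Suppose that (C) fails for $x$ and $a$. Let $G$ be the graph of open
  edges of colour $a$, and let $B_i$ be the ball of radius $i$ around $x$
  in $G$. Since $w(B_{R+1})\le w(X)\le\gamma^{-1}w(B_1)$, there is an
  $r\in\{1,\dots,R\}$ with
  \begin{equation}\label{eq:growth}
   w(B_{r+1})\le\gamma^{-1/R}w(B_r).
  \end{equation}
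  Let $T$ be a breadth-first search tree of $G[B_r]$ rooted at $x$, and let
  $H$ be $G[B_r]$ with the edges of $T$ removed. Call an edge of $H$
  \emph{level} if its ends have the same depth, and let $Z$ be the set of
  ends of level edges. Let $D_i$ be the set of vertices at distance exactly
  $i$ from $Z$ in $H$. These sets are disjoint, so for some
  $i\in\{1,\dots,R\}$ we have
  \begin{equation}\label{eq:layer}
   w(D_i)\le w(B_r)/R .
  \end{equation}
  Put $B'=D_0\cup\dots\cup D_{i-1}$ and $B''=B_r\setminus(B'\cup D_i)$. No
  edge of $H$ joins $B'$ to $B''$.

  Every edge $uv$ of $H[B']$ is odd. Indeed, it is the last edge of a path
  of $H$ that has at most $R+1$ edges and begins with a level edge. This is
  clear if $uv$ is itself level. Otherwise, take a shortest path of $H$
  from $Z$ to $\{u,v\}$, and extend it by a level edge at one end and by
  $uv$ at the other. Lemma~\ref{lem:ears} now puts $uv$ on an odd cycle of
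  colour $a$ and length at most $7R+3<n$.

  On the other hand, $H[B'']$ has no level edge, because $Z\subseteq B'$.
  So the vertices of $B''$ of even depth and those of odd depth form two
  independent sets of $H$. Let $I$ be one of these with
  $w(I)\ge w(B'')/2$.

  We change the configuration as follows.
  \begin{itemize}\itemsep=0pt
   \item Discard the edges of $T$, charging each to its deeper end.
   \item Delete from $X$ all vertices of $B_{r+1}\setminus(B'\cup I)$.
   \item For $y\in B'$, move $a$ from $O(y)$ to $S(y)$.
   \item For $y\in I$, remove $a$ from $O(y)$.
  \end{itemize}
  A surviving vertex receives at most one new charge, and only if $a$
  leaves $O(y)$. Hence (A) is preserved. Before the change, each
  undiscarded edge of colour $a$ inside $X$ with an end in $B_r$ was open,
  and so had its other end in $B_{r+1}$. The only such edges left are those
  of $H[B']$, which are odd and have become settled. Hence (B) is
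  preserved.

  The weights of the vertices of $B'$ have been multiplied by $\beta/2$,
  those of $I$ by $\beta$, and those outside $B_{r+1}$ are unchanged. In
  terms of the old weights, \eqref{eq:layer} and \eqref{eq:growth} show
  that the new weight of $B'\cup I$ is at least
  $$
   \frac\beta2\big(w(B')+w(B'')\big)
   \ge\frac\beta2\Big(1-\frac1R\Big)w(B_r)
   =\gamma^{-1/R}w(B_r)\ge w(B_{r+1}).
  $$
  So $w(X)$ has not decreased. Finally, $x$ has either been deleted or lost
  $a$ from $O(x)$, so $\sum_{y\in X}|O(y)|$ has decreased.
 \end{proof}

 In view of Lemma~\ref{lem:reduce}, it remains to bound the weight of the
 final configuration.

 \begin{lemma}\label{lem:weight}
  For every $\eps>0$ there is an $n_0$, independent of $k$, such that for
  odd $n\ge n_0$ every configuration satisfying (C) has
  $$
   w(X)\le\Big(\frac12+3\eps\Big)n\cdot k^{k/n}.
  $$
 \end{lemma}

 \begin{proof}
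  Write $W=w(X)$. Divide $X$ into the classes
  $$
   X_{p,s}=\{x\in X:\ |O(x)|=p,\ |S(x)|=s\}.
  $$
  All vertices of $X_{p,s}$ have the same weight, which is at most
  $2^{-p-s}$. Call a class \emph{light} if its weight is at most
  $4k\gamma W$, and \emph{heavy} otherwise. The light classes have total
  weight at most
  \begin{equation}\label{eq:light}
   (k+1)^2\cdot4k\gamma W\le9W/n .
  \end{equation}

  Let $X_{p,s}$ be a heavy class with $m$ vertices. By (C), each of its
  vertices is joined by open edges to at most $m/4$ others in the class. By
  (A), the class contains at most $km$ discarded edges. If $m\ge10k$, the
  number of settled edges in the class is therefore at least
  $$
   \binom m2-\frac{m^2}8-km\ge\frac{m^2}4 .
  $$
  These edges are odd, and each vertex meets at most $s$ colours on them.
  Hence Lemma~\ref{lem:crude} shows that every heavy class satisfies
  \begin{equation}\label{eq:heavy}
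   |X_{p,s}|\le16s^2n+10k .
  \end{equation}
  Since $\sum_{p,s\ge0}2^{-p-s}(16s^2n+10k)=192n+40k$, it follows from
  \eqref{eq:light} and \eqref{eq:heavy} that, for large $n$,
  \begin{equation}\label{eq:rough}
   W\le200(n+k).
  \end{equation}

  Choose $J$ with $\sum_{p+s>J}2^{-p-s}(16s^2+10)\le\eps$, and put
  $K=(J+1)^2(16J^2+10)$. Let $\delta<1$ be given by Lemma~\ref{lem:few} for
  $\eps,J,K$, and put $c=\delta/K$. All these constants depend only on
  $\eps$.

  If $k>cn$, then $(k/e)^{k/n}\ge(cn/e)^c\ge400$ for large $n$. In this
  case \eqref{eq:rough} gives
  $$
   W\le200ne^{k/n}\le\frac n2\cdot k^{k/n}.
  $$

  Suppose now that $k\le cn$, so in particular $k\le n$. Let $Y$ be the
  union of the heavy classes with $p+s\le J$. By \eqref{eq:heavy}, we have
  $|Y|\le Kn$, and the other heavy classes have total weight at most
  $\eps n$. Consider the graph of undiscarded edges inside $Y$. It has at
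  most $k|Y|\le\delta n^2$ non-adjacent pairs. By (B), a vertex $x$ meets
  $j(x)\le|O(x)|+|S(x)|\le J$ colours in it, and so $w(x)\le2^{-j(x)}$.
  Lemma~\ref{lem:few} gives $w(Y)\le(\frac12+\eps)n$. Together with
  \eqref{eq:light}, this yields
  $$
   \Big(1-\frac9n\Big)W\le\Big(\frac12+2\eps\Big)n,
  $$
  and so $W\le(\frac12+3\eps)n$ for large $n$.
 \end{proof}

 \begin{proof}[Proof of Theorem~\ref{thm:main}]
  For large $n$ we have $R\ge n/9$, and hence
  $$
   k\log\frac\beta2\le\frac kR\big(\log(k^3n)+2\big)
   \le\frac{9k}n\,(3\log k+\log n+2).
  $$
  If $n\le k^2$, the right-hand side is at most $72k(\log k)/n$. If
  $n>k^2$, it is at most
  $$
   \frac{27k\log k}n+\frac{9(\log n+2)}{\sqrt n}
   \le\frac{27k\log k}n+\eps,
  $$
  provided that $n$ is large in terms of $\eps$. In both cases
  $\beta^k\le e^{\eps}2^kk^{72k/n}$. By Lemmas~\ref{lem:reduce}
  and~\ref{lem:weight},
  $$
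   N\le\beta^kw(X)\le e^{\eps}(1+6\eps)\,2^{k-1}n\cdot k^{73k/n}.
  $$
  Since $\eps>0$ is arbitrary, the theorem follows.
 \end{proof}

 \begin{remark}
  The total number of colours played no role in the proof. Thus
  Theorem~\ref{thm:main} and Corollary~\ref{cor:main} also hold for
  \emph{$k$-local} colourings, in which any number of colours may be used
  as long as each vertex meets at most $k$ of them.
 \end{remark}

 \begin{remark}\label{rem:exact}
  Our argument does not decide whether \eqref{eq:lower} is an equality for
  $n\ge Ck\log k$. That question contains a problem of Erd\H{o}s and Graham
  \cite{EG}. Let $L(k)$ be the least integer such that every $k$-colouring
  of $K_{2^k+1}$ has a monochromatic odd cycle of length at most $L(k)$. If
  $n<L(k-1)$, take a $(k-1)$-colouring of $K_{2^{k-1}+1}$ with no
  monochromatic odd cycle of length at most $n$, and replace each vertex
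  with a copy of $K_{n-1}$ in a new colour. As observed in \cite{DJ}, this
  gives a counterexample to the conjecture, exceeding \eqref{eq:lower} by
  $n-1$. So equality for all $n\ge Ck\log k$ would imply
  $L(k)=O(k\log k)$, whereas the best published bound, due to Janzer and
  Yip \cite{JY}, is $L(k)=O(k^{3/2}2^{k/2})$.
 \end{remark}

\end{document}
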